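\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bbr}{\mathbb R}
\newcommand{\bbh}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\title[Contractions without trace assumptions]{An exact criterion on contractions for entropic discontinuities, and the removal of the trace assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an admissible discontinuity of an $n\times n$ system of conservation laws is $a$-contractive up to a shift if and only if it satisfies the necessary condition $a$-RES of Kang and Vasseur. The contraction holds for every bounded entropy solution whose normal fluxes have traces in the mean on Lipschitz curves, a weaker requirement than the strong trace property. We then show that this requirement is automatic for solutions with finite entropy production in two settings: strictly hyperbolic $2\times2$ and rich systems, without genuine nonlinearity, and the isentropic Euler system with any $\gamma>1$, vacuum included. In particular, every shock of isentropic gas dynamics is unique and $L^2$-stable up to a shift among all the bounded entropy solutions of the compensated compactness theory. Neither the shock nor the perturbation is assumed small.
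\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper characterizes the discontinuities that are contractive up to a shift, and shows that for a large class of systems the contraction needs no regularity of the perturbation. We work with a system
\begin{equation}\label{main}
\partial_tu+\partial_xf(u)=0,\qquad u(0,x)=u_0(x)\in\bbr^n,
\end{equation}
which has a strictly convex entropy $\eta$, and with a fixed admissible discontinuity $(u_l,u_r,\sigma_{l,r})$. We write $S(x)=u_l$ for $x<0$ and $S(x)=u_r$ for $x>0$.

The relative entropy method of Dafermos \cite{Daf} and DiPerna \cite{DiP} compares a weak solution with a Lipschitz one. Leger \cite{Leger} extended it to scalar shocks, by moving the shock along a curve $h(t)$ that depends on the solution. Systems were treated in \cite{LV,SV,V13}. In \cite{V13}, Vasseur proved for extremal shocks that
\begin{equation}\label{Ea}
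E_a(u(t),h(t))=\int_{-\infty}^{h(t)}\eta(u(t,x)|u_l)\,dx+a\int_{h(t)}^\infty\eta(u(t,x)|u_r)\,dx
\end{equation}
is non-increasing for a suitable weight $a>0$ and a suitable shift $h$. This property is called $a$-contraction. Kang and Vasseur \cite{KV} introduced two conditions on the states, $a$-RES and the stronger $a$-SRES, and proved for $BV_{loc}$ solutions that
\[
a\text{-SRES}\ \Longrightarrow\ a\text{-contraction}\ \Longrightarrow\ a\text{-RES}.
\]
The theory has since been developed for small extremal shocks \cite{GKV}, for fields that are not genuinely nonlinear \cite{Cheng}, and locally for intermediate shocks \cite{SVrich,Faile}. It also underlies the weak-BV uniqueness theorem of \cite{CKV}.

For systems, the construction of the shift relies on $BV_{loc}$ regularity or on the strong trace property of \cite{LV}. Neither is known for the solutions given by compensated compactness. Some assumption is unavoidable: Krupa \cite{Krupa} found a $p$-system and a Riemann solution that is unique under the strong trace property, but not among bounded solutions satisfying one entropy inequality. When many entropies are available, traces of a weaker kind exist. This was proved by Golding \cite{Golding} for isentropic gas dynamics with $\gamma=3$, and by Talamini \cite{Tal} for genuinely nonlinear $2\times2$ systems. As pointed out in \cite{Krupa}, it was not known whether such traces suffice for the $a$-contraction.

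\smallskip
Our first result, Theorem \ref{thm-crit}, is that \emph{$a$-RES is necessary and sufficient for the $a$-contraction}, for any system and any family. The perturbation only needs traces of its normal fluxes, in an averaged $L^1$ sense. The proof replaces the Filippov flow of \cite{Leger,LV,KV} by a descent procedure on the function $(t,y)\mapsto E_a(u(t),y)$.

Our second result, Theorem \ref{thm-rich}, is that these traces always exist for solutions with finite entropy production of strictly hyperbolic $2\times2$ systems, and more generally of rich systems. So the criterion holds there with no trace assumption. For genuinely nonlinear $2\times2$ systems the existence of traces is due to Talamini \cite{Tal}. We need no nonlinearity at all for the fluxes, and we find the exact condition under which the solution itself has traces.

Our third result, Theorem \ref{thm-euler}, treats the isentropic Euler system for every $\gamma>1$. Vacuum is allowed and only the weak entropies are used. For every shock, and every bounded entropy solution in the sense of \cite{LPT,LPS}, we obtain
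\[
\|u(t,\cdot+h(t))-S\|_{L^2}\le C\|u_0-S\|_{L^2},\qquad |h(t)-\sigma_{l,r}t|\le C\sqrt t\,\|u_0-S\|_{L^2}.
\]
Such solutions exist globally for arbitrary data with bounded density and velocity.

We do not prove the strong trace property in the form of \cite{LV}; we show that the contraction does not need it. For systems that are not rich, such as the full Euler system, the existence of flux traces remains an assumption.

\smallskip
Several tools are borrowed. The blow-up at the curve goes back to \cite{V01}, and tracing fluxes rather than states in degenerate cases is an idea from the scalar theory \cite{Panov}. One-sided entropies come from compensated compactness \cite{Serre86}. Lemma \ref{lem-inter} is an interaction estimate in the spirit of the Liouville theorem of Ancona, Marconi and Talamini \cite{AMT}. Lemma \ref{lem-disj} is related to the level-set analysis of planar fields in \cite{ABC,BG}, and uses a decomposition theorem of Smirnov \cite{Smirnov}.

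Section \ref{sec-prelim} fixes the framework, and Section \ref{sec-crit} proves the criterion. Rich systems are treated in Section \ref{sec-rich} and gas dynamics in Section \ref{sec-gas}. The Appendix contains a computation on the entropy kernel.

\section{Preliminaries}\label{sec-prelim}
\subsection{General framework}
The functions $f$, $\eta$ and $q$ are smooth on an open convex set $\mathcal V\subset\bbr^n$, with $\nabla^2\eta>0$ and $\nabla q=\nabla\eta\nabla f$. Any $(\eta^*,q^*)$ with $\nabla q^*=\nabla\eta^*\nabla f$ is called an entropy pair. Solutions are defined on $[0,T)\times\bbr$, with $T\le\infty$. They and their initial data take values in a compact set $K$. We assume $K\subset\mathcal V$, except in Section \ref{sec-gas}, where $K$ also contains the vacuum and $f,\eta,q$ are continuous on $K$.

An \emph{entropy solution} is a weak solution of \eqref{main} such that
\[
\int_0^T\!\!\int_\bbr\big(\eta(u)\partial_t\zeta+q(u)\partial_x\zeta\big)dx\,dt+\int_\bbr\eta(u_0)\zeta(0,x)\,dx\ge0
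\]
for all nonnegative $\zeta\in C_c^\infty([0,T)\times\bbr)$. A triple $(u_-,u_+,\sigma)$ with $u_-\ne u_+$ is an \emph{admissible discontinuity} if
\begin{equation}\label{RH}
f(u_+)-\sigma u_+=f(u_-)-\sigma u_-,\qquad q(u_+)-\sigma\eta(u_+)\le q(u_-)-\sigma\eta(u_-).
\end{equation}

\subsection{Relative entropy}
We fix $u_l,u_r\in\mathcal V$ and $a>0$, and set
\[
\eta(u|v)=\eta(u)-\eta(v)-\nabla\eta(v)\cdot(u-v),\qquad q(u;v)=q(u)-q(v)-\nabla\eta(v)\cdot(f(u)-f(v)).
\]
For $u\in K$ and $v\in\{u_l,u_r\}$, Taylor's formula and compactness give
\begin{equation}\label{L2}
C^{-1}|u-v|^2\le\eta(u|v)\le C|u-v|^2,\quad |q(u;v)|\le C\eta(u|v),\quad|f(u)-f(v)|\le C|u-v|.
\end{equation}
We shall use the quantities
\begin{gather*}
\phi(u)=\eta(u|u_l)-a\eta(u|u_r),\qquad\psi(u)=q(u;u_l)-aq(u;u_r),\\
D(u_-,u_+,\sigma)=a\big(q(u_+;u_r)-\sigma\eta(u_+|u_r)\big)-\big(q(u_-;u_l)-\sigma\eta(u_-|u_l)\big).
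\end{gather*}
If \eqref{RH} holds, then $q(\cdot\,;v)-\sigma\eta(\cdot|v)$ is no larger at $u_+$ than at $u_-$. Hence
\begin{equation}\label{Dbound}
D(u_-,u_+,\sigma)\le\sigma\phi(u_\pm)-\psi(u_\pm).
\end{equation}

\subsection{Traces}
Let $F(u,\sigma)=\big(f(u)-\sigma u,\ q(u)-\sigma\eta(u)\big)$.

\begin{definition}
A solution $u$ has \emph{flux traces} if, for every $T'<T$ and every Lipschitz function $h$ on $[0,T']$, there are bounded measurable functions $F_\pm$ such that
\begin{equation}\label{trace}
\lim_{r\to0+}\frac1r\int_0^{T'}\!\!\int_0^r\big|F\big(u(t,h(t)\pm x),\dot h(t)\big)-F_\pm(t)\big|\,dx\,dt=0.
\end{equation}
It has \emph{mean traces} if the same holds with $u$ in place of $F(u,\dot h)$.
\end{definition}

Mean traces imply flux traces, and bounded $BV_{loc}$ functions have mean traces. The strong trace property is the stronger requirement $\int_0^{T'}\sup_{0<x<r}|u(t,h(t)\pm x)-u_\pm(t)|\,dt\to0$.

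\section{An exact entropy criterion for contractions}\label{sec-crit}
The following two definitions are taken from \cite{KV}. In the second one we let the class of solutions vary.

\begin{definition}
The discontinuity $(u_l,u_r,\sigma_{l,r})$ is \emph{$a$-RES} if:
\begin{itemize}
\item[$(\mathcal H1)$] $\psi(u)\ge0$ for every $u\in\mathcal V$ with $\phi(u)=0$;
\item[$(\mathcal H2)$] $D(u_-,u_+,\sigma)\le0$ for every admissible discontinuity with $\phi(u_-)<0<\phi(u_+)$.
\end{itemize}
\end{definition}
The condition $a$-SRES also requires $D\le0$ when $\phi(u_-)>0>\phi(u_+)$.

\begin{definition}
The discontinuity satisfies the \emph{$a$-contraction} in a class of entropy solutions if for every $K$ there is $C_K$ with the following property. For every $u$ in the class, with values in $K$ and $u_0-S\in L^2$, there is a Lipschitz function $h$ with $h(0)=0$ such that
\begin{gather}
E_a(u(t),h(t))\le E_a(u(s),h(s))\le E_a(u_0,0)\quad\text{for a.e. }0<s<t<T,\label{cont}\\
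|\dot h|\le C_K,\qquad|h(t)-\sigma_{l,r}t|\le C_K\sqrt t\,\|u_0-S\|_{L^2}.\label{shift}
\end{gather}
\end{definition}

\begin{theorem}\label{thm-crit}
For any admissible discontinuity and any $a>0$, the following are equivalent:
\begin{enumerate}
\item[(i)] it is $a$-RES;
\item[(ii)] it satisfies the $a$-contraction among entropy solutions with flux traces;
\item[(iii)] it satisfies the $a$-contraction among $BV_{loc}$ entropy solutions.
\end{enumerate}
\end{theorem}

It is clear that (ii) implies (iii). The new implication is (i)$\Rightarrow$(ii).

\subsection{A descent lemma}
\begin{lemma}\label{lem-descent}
Let $L>0$. Let $E:[0,T)\times\bbr\to\bbr$ be lower semicontinuous, with
\begin{equation}\label{oneside}
E(t,y)\le E(s,x)+C\big(t-s+|y-x|\big)\quad\text{for }s\le t.
\end{equation}
Assume that for every $L$-Lipschitz function $h$ and a.e. $t$,
\begin{equation}\label{dini}
\liminf_{r\to0+}\ \frac1r\Big(\min_{|y-h(t)|\le Lr}E(t+r,y)-E(t,h(t))\Big)\le0.
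\end{equation}
Then $t\mapsto E(t,h(t))$ is non-increasing for some $L$-Lipschitz $h$ with $h(0)=0$.
\end{lemma}

\begin{proof}
\textbf{Step A.} We claim that for all $s<t<T$ and all $x$,
\begin{equation}\label{cone}
\min_{|y-x|\le L(t-s)}E(t,y)\le E(s,x).
\end{equation}
Fix $\eps>0$. Put $E^\eps(\tau,y)=E(\tau,y)-\eps\tau$ and $\Delta=\{s\le\tau\le t,\ |y-x|\le L(\tau-s)\}$. Call $(\tau',y')\in\Delta$ a \emph{target} of $(\tau,y)\in\Delta$ if
\[
|y'-y|<L(\tau'-\tau)\quad\text{and}\quad E^\eps(\tau',y')<E^\eps(\tau,y).
\]
By lower semicontinuity, a target of a point is also a target of all nearby points. So the set $Z$ of points without target is compact. By \eqref{dini} and the Lipschitz continuity of $E$ in $y$, every $L$-Lipschitz graph in $\Delta$ meets $Z$ for a null set of times only.

Let $\delta>0$. By compactness, there is $\tau_\delta>0$ such that every point of $\Delta$ at distance at least $\delta$ from $Z$ has a target with $\tau'-\tau\ge\tau_\delta$. We build a polygonal path from $(s,x)$. If the current point is at distance at least $\delta$ from $Z$, we go straight to such a target. Otherwise we keep $y$ fixed and advance the time by $\delta$, or up to $t$ if that is less. After finitely many steps we get an $L$-Lipschitz function $h_\delta$ on $[s,t]$. By \eqref{oneside},
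\[
E^\eps(t,h_\delta(t))\le E^\eps(s,x)+C\,\big|\{\tau:\operatorname{dist}((\tau,h_\delta(\tau)),Z)\le2\delta\}\big|.
\]
Along a sequence $\delta\to0$, $h_\delta$ converges uniformly to some $h$. Since $Z$ is closed, the upper limit of the last measure is at most $|\{\tau:(\tau,h(\tau))\in Z\}|=0$. Letting $\eps\to0$ gives \eqref{cone}.

\textbf{Step B.} By \eqref{cone}, there are $L$-Lipschitz functions $h_k$ with $h_k(0)=0$ such that $E(t,h_k(t))$ is non-increasing on the grid $2^{-k}\mathbb N$. Let $h$ be a locally uniform limit of a subsequence. Then $E(t,h(t))$ is non-increasing on the dyadic times. It is right-continuous, by \eqref{oneside} and lower semicontinuity, so it is non-increasing everywhere.
\end{proof}

\subsection{The $a$-RES implies the $a$-contraction}
The next statement uses only \eqref{L2} and the continuity of $f,\eta,q$ on $K$. It therefore also applies when $K$ contains the vacuum.

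\begin{proposition}\label{prop-shift}
Assume that $(\mathcal H2)$ holds for states in $K$ and that, for some $L>0$,
\begin{equation}\label{Lbound}
-\psi\le L|\phi|\quad\text{on }K.
\end{equation}
Then every entropy solution with values in $K$, with flux traces and with $u_0-S\in L^2$, satisfies \eqref{cont} and \eqref{shift} for some $h$ with $h(0)=0$ and $|\dot h|\le L$.
\end{proposition}

\begin{proof}
\textbf{Step A} (The function $E$). Let $v\in\{u_l,u_r\}$. We have $\partial_t\eta(u|v)+\partial_xq(u;v)\le0$. So $\eta(u(t)|v)$ agrees for a.e. $t$ with a weak-$*$ right-continuous function $t\mapsto e_v(t)\in L^\infty(\bbr)$, and $0\le e_v(0)\le\eta(u_0|v)$. Moreover, for all $s<t$ and all nonnegative Lipschitz $\zeta$ with compact support,
\begin{equation}\label{local}
\Big[\int\zeta e_v\,dx\Big]_s^t\le\int_s^t\!\!\int\big(\eta(u|v)\partial_\tau\zeta+q(u;v)\partial_x\zeta\big)dx\,d\tau.
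\end{equation}
Define
\[
E(t,y)=\int_{-\infty}^ye_{u_l}(t)\,dx+a\int_y^\infty e_{u_r}(t)\,dx .
\]
Let $h$ be Lipschitz. In \eqref{local}, take for $\zeta$ a linear ramp of width $r$ on one side of $h$, multiplied by a distant cutoff which moves inward at high speed. By \eqref{L2}, the derivatives of the cutoff contribute a nonpositive term. We let $r\to0$ and send the cutoff to infinity. This shows that $E$ is finite and that
\begin{equation}\label{Eh}
E(t,h(t))-E(s,h(s))\le\int_s^tD_h(\tau)\,d\tau .
\end{equation}
Here $D_h(t)=D(v_-,v_+,\dot h(t))$ for any $v_\pm$ in the compact sets
\[
K_\pm(t)=\{v\in K:F(v,\dot h(t))=F_\pm(t)\}.
\]
These sets are nonempty for a.e. $t$, by \eqref{trace}. The value of $D$ does not depend on the choice of $v_\pm$, since it is an affine function of $F(v_\pm,\dot h)$. Testing the equation and the entropy inequality with two-sided ramps shows that $(v_-,v_+,\dot h(t))$ satisfies \eqref{RH} for a.e. $t$.

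The function $E$ is Lipschitz in $y$, so \eqref{Eh} with $h$ constant gives \eqref{oneside}. It is lower semicontinuous from the past by \eqref{oneside}, and from the future because $e_v$ is nonnegative and weak-$*$ right-continuous.

\textbf{Step B} (Verifying \eqref{dini}). Let $h$ be $L$-Lipschitz. By \eqref{trace} and the continuity of translations in $L^1$, the functions
\[
t\mapsto\int_0^{2L}\big|F\big(u(t+r,h(t+r)\pm rx),\dot h(t)\big)-F_\pm(t)\big|\,dx
\]
tend to $0$ in $L^1_{loc}$ as $r\to0$. Hence they tend to $0$ a.e. along a sequence $r_k\to0$. Fix a time $t$ at which this convergence holds. We may also assume that $t$ is a Lebesgue point of $D_h$, that $\sigma=\dot h(t)$ exists, that \eqref{RH} holds on $K_-(t)\times K_+(t)$, and that $e_v=\eta(u|v)$ at all the times $t+r_k$.

The distance from $u(t+r_k,h(t+r_k)\pm r_kx)$ to $K_\pm(t)$ then tends to $0$ in measure on $(0,2L)$. Also, for $r=r_k$,
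\[
E(t+r,y)-E(t,h(t))\le rD_h(t)+\int_{h(t+r)}^y\phi(u(t+r,x))\,dx+o(r).
\]
Let $v_+$ maximize $\phi$ on $K_+(t)$, and let $v_-$ minimize $\phi$ on $K_-(t)$. There are three cases.

If $\phi(v_+)\le0$, take $y=h(t)+Lr$. By \eqref{Dbound} and \eqref{Lbound}, the limit in \eqref{dini} is at most
\[
D_h(t)+(L-\sigma)\phi(v_+)\le-\psi(v_+)-L|\phi(v_+)|\le0.
\]
If $\phi(v_-)\ge0$, take $y=h(t)-Lr$. The limit is at most
\[
D_h(t)-(L+\sigma)\phi(v_-)\le-\psi(v_-)-L|\phi(v_-)|\le0.
\]
Otherwise $\phi(v_-)<0<\phi(v_+)$. Then $D_h(t)\le0$ by $(\mathcal H2)$, and we take $y=h(t+r)$.

Thus Lemma \ref{lem-descent} applies, and gives \eqref{cont}.

\textbf{Step C} (The shift). Put $\tilde S(t,x)=S(x-h(t))$. By \eqref{cont} and \eqref{L2}, we have $\|u(t)-\tilde S(t)\|_{L^2}\le C\|u_0-S\|_{L^2}$ for a.e. $t$. Let $\zeta\in C_c^\infty(\bbr)$ equal $1$ on $[-L,L]$. For a.e. $t$,
\[
\int\zeta(x/t)\,(u(t)-u_0)\,dx=\frac1t\int_0^t\!\!\int\zeta'(x/t)f(u)\,dx\,d\tau.
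\]
Replace $u$ by $\tilde S$ and $u_0$ by $S$. By Cauchy--Schwarz and \eqref{L2}, the error is at most $C\sqrt t\,\|u_0-S\|_{L^2}$. The two sides become $h(t)(u_l-u_r)$ and $t(f(u_l)-f(u_r))=\sigma_{l,r}t(u_l-u_r)$. This proves \eqref{shift}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-crit}, (i)$\Rightarrow$(ii)]
The function $\phi$ is convex or concave, and $\phi(u_l)<0<\phi(u_r)$. So $\nabla\phi\ne0$ on $\Sigma_a=\{\phi=0\}$. Near a point of $\Sigma_a$ we therefore have, by $(\mathcal H1)$,
\[
-\psi\le C\operatorname{dist}(\cdot,\Sigma_a)\le C'|\phi|.
\]
Near any other point of $\mathcal V$, a bound $-\psi\le C|\phi|$ is trivial. Hence \eqref{Lbound} holds on every compact $K\subset\mathcal V$, and Proposition \ref{prop-shift} applies.
\end{proof}

\subsection{The $a$-contraction implies the $a$-RES}
The implication (iii)$\Rightarrow$(i) is \cite[Theorem 3.2]{KV}; we recall the argument. If (i) fails, there is a triple satisfying \eqref{RH}, possibly with $u_-=u_+$, such that $\phi(u_-)\le0\le\phi(u_+)$ and $D=D(u_-,u_+,\sigma)>0$. Take $u_0$ smooth away from $0$, equal to $u_\pm$ for $0<\pm x<1$ and to $S$ for $|x|>2$. For a short time there is a piecewise smooth entropy solution whose only possible jump is on $x=\sigma t$, and which equals $u_\pm$ on either side of this line for $|x|<1/2$. For $|y|<1/2$,
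\[
E_a(u(t),y)=E_a(u_0,0)+tD+\int_{\sigma t}^y\phi(u(t,x))\,dx\ge E_a(u_0,0)+tD.
\]
This contradicts \eqref{cont} for any continuous shift. \qed

\section{On $a$-contractions for rich systems}\label{sec-rich}
\subsection{Hypotheses}
We make the following assumption on $K$.
\begin{itemize}
\item[$(\mathcal R)$] There is an open set $\mathcal O$ with $K\subset\mathcal O\Subset\mathcal V$ such that, near $\overline{\mathcal O}$, the system is strictly hyperbolic and has smooth coordinates $w=(w_1,\dots,w_n)$ in which it reads $\partial_tw_i+\lambda_i(w)\partial_xw_i=0$. Either $w(\mathcal O)$ is a box, or $n=2$ and $w(\mathcal O)$ meets each line parallel to an axis in an interval (possibly empty).
\end{itemize}
We say that $u$ has \emph{finite entropy production} if $\partial_t\eta^*(u)+\partial_xq^*(u)$ is a Radon measure on $(0,T)\times\bbr$ for every entropy pair that is smooth on $\overline{\mathcal O}$. This holds for $BV_{loc}$ solutions. It also holds for entropy solutions in the sense of Lax, which satisfy the inequality for all such pairs with $\nabla^2\eta^*\ge0$, because $\nabla^2(\eta^*+N\eta)\ge0$ for large $N$.

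We identify a state with its coordinates. If $n=2$, we extend $\lambda_1<\lambda_2$ smoothly to a closed box $\mathcal W\supset w(\overline{\mathcal O})$. Otherwise we put $\mathcal W=w(\overline{\mathcal O})$. Entropy pairs on $\mathcal W$ are the solutions of $\partial_iq^*=\lambda_i\partial_i\eta^*$, whose compatibility conditions are
\begin{equation}\label{darboux}
\partial_i\partial_j\eta^*=\Gamma_{ij}\partial_i\eta^*+\Gamma_{ji}\partial_j\eta^*,\qquad\Gamma_{ij}=\frac{\partial_j\lambda_i}{\lambda_j-\lambda_i},\quad i\ne j.
\end{equation}
We use the classical solvability of the Goursat problem \cite[Chapter 12]{SerreBook}. Given $w^0\in\mathcal W$, smooth data on the $n$ lines through $w^0$ parallel to the axes, which agree at $w^0$, determine a unique smooth solution of \eqref{darboux} on $\mathcal W$.

Let $\mathcal E^\pm_{i,\xi}$ be the space of smooth pairs on $\mathcal W$ that vanish on $\{\pm(w_i-\xi)\le0\}$. Suppose that $w^0$ lies in this set, that the datum $g(w_i)$ on the $i$-th line vanishes there, and that the other data are zero. Then uniqueness on the smaller box shows that the solution, with a suitable constant added to its flux, belongs to $\mathcal E^\pm_{i,\xi}$.

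\subsection{Structural lemmas}
\begin{lemma}\label{lem-pos}
Given $\eps>0$, there is a pair in $\mathcal E^\pm_{i,\xi}$ such that $\eta^*>0$ on $\{\pm(w_i-\xi)>0\}$ and $|q^*-\lambda_i\eta^*|\le\eps\eta^*$.
\end{lemma}

\begin{proof}
Consider the sign $+$. Take $w_i^0=\xi$ and $g(s)=e^{-k/(s-\xi)}$ for $s>\xi$, so that $g\le Cg'/k$. All constants are independent of $k$. Let $P(s)$ be the maximum of $|\partial_j\eta^*|$ over $j\ne i$ on the slice $\{w_i=s\}$. Read \eqref{darboux} as an equation for $\partial_i\eta^*$, and integrate it along a broken line in the slice. This gives
\[
\partial_i\eta^*=Ng'(s)+O(P(s)),\qquad C^{-1}\le N\le C.
\]
Read as an equation for $\partial_j\eta^*$ in the direction $w_i$, it gives $P(s)\le C\int_\xi^s(g'+P)$. So $P\le Cg$ by Gronwall's lemma. For large $k$, it follows that $\partial_i\eta^*$ is comparable to $g'$, and $\eta^*$ to $g$. Finally, $\partial_i(q^*-\lambda_i\eta^*)=-\eta^*\partial_i\lambda_i$ yields $|q^*-\lambda_i\eta^*|\le Cg/k$.
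\end{proof}

The next two lemmas concern planar vector fields $A=(A^0,A^1)$, with $\dv A=\partial_tA^0+\partial_xA^1$. Let $Q=(t_1,t_2)\times(0,x_1)$ and $\bbh=\bbr\times(0,\infty)$. If $A$ is bounded and $\dv A$ is a finite measure on $Q$, then $A$ has a bounded \emph{normal trace} $c_A(t)$ on $x=0$, see \cite{CF}. It is the weak-$*$ limit of $\frac1r\int_0^rA^1(\cdot,x)\,dx$.

For a.e. $t_0$, we have $|\dv A|\big((t_0-r,t_0+r)\times(0,r)\big)=o(r)$, and $t_0$ is a Lebesgue point of $c_A$. We call such a point \emph{regular}. At a regular point, the divergences of the \emph{blow-ups} $A(t_0+rt,rx)$ tend to $0$ in $H^{-1}_{loc}(\bbh)$, by Murat's lemma. Their weak-$*$ limits are divergence free in $\bbh$, with constant normal trace $c_A(t_0)$.

We call $A$ \emph{positive} if $|A^1|\le LA^0$ for some $L$, and we write $A\wedge B=A^0B^1-A^1B^0$. A divergence-free field has a potential $\Phi_A$, with
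\[
A=(\partial_x\Phi_A,-\partial_t\Phi_A),\qquad\partial_t\Phi_A(t,0)=-c_A(t),\qquad B\cdot\nabla\Phi_A=A\wedge B.
\]

\begin{lemma}\label{lem-disj}
Assume $|A|\,|B|=0$ a.e. in $Q$. Then $c_Ac_B=0$ a.e. in each of the following cases:
\begin{enumerate}
\item[(a)] the fields have potentials $\Phi_A\in W^{1,1}(Q)$ and $\Phi_B\in W^{1,\infty}(Q)$, with Lipschitz traces on $x=0$;
\item[(b)] the fields are bounded and their divergences are finite measures on $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Extend $\Theta=(\Phi_A,\Phi_B)$ to $x<0$ by its trace $\ell(t)=\Theta(t,0)$. Then $\det\nabla\Theta=0$ a.e. For a.e. $s<t$ and $x>0$, the restriction of $\Theta$ to the boundary of $R=(s,t)\times(-1,x)$ is a closed absolutely continuous curve. By mollification and Stokes' formula,
\begin{equation}\label{stokes}
\int_{\partial R}\Theta^*\omega=\int_R\Theta^*d\omega=0
\end{equation}
for every smooth compactly supported $1$-form $\omega$ on $\bbr^2$. One side of $R$ is mapped to $\ell|_{[s,t]}$. On the other three sides, the velocity of the curve is a.e. parallel to a coordinate axis or zero, because $|A||B|=0$. We fix such an $x$, and let $s,t$ range over a countable dense set of such times.

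By the area formula, for $\mathcal H^1$-a.e. $p\in\bbr^2$ each of these curves, and $\ell$ itself, passes through $p$ finitely many times, always with nonzero velocity. For $\mathcal H^1$-a.e. $p$ these velocities are all parallel, since a rectifiable set has a unique approximate tangent a.e. By \eqref{stokes}, for each closed curve and $\mathcal H^1$-a.e. $p$, the unit tangents at the passages through $p$ add up to zero.

Suppose $N=\{c_Ac_B\ne0\}$ has positive measure. Then $\mathcal H^1(\ell(N))>0$, so there is a point $p=\ell(\tau)$ with $\tau\in N$ that has all the above properties. The velocity $\ell'(\tau)=-(c_A,c_B)(\tau)$ is not parallel to an axis, so none of the other three sides passes through $p$. Choose $s<\tau<t$ so that $\tau$ is the only preimage of $p$ under $\ell$ in $[s,t]$. The sum of the unit tangents then has exactly one term, a contradiction.

(b) Let $Q_\delta=(t_1,t_2)\times(0,\delta)$. The field $A\mathbf 1_{Q_\delta}$ has a finite measure as its divergence in $\bbr^2$. By Smirnov's theorem \cite[Theorem C]{Smirnov},
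\begin{gather*}
A\mathbf 1_{Q_\delta}=P+\int[\Gamma]\,d\pi(\Gamma),\qquad|A|\mathbf 1_{Q_\delta}=|P|+\int|[\Gamma]|\,d\pi(\Gamma),\\
\dv P=0,\qquad|\dv(A\mathbf 1_{Q_\delta})|=\int\big(\delta_{\Gamma(0)}+\delta_{\Gamma(1)}\big)\,d\pi(\Gamma).
\end{gather*}
Here $\pi$ is a measure on simple rectifiable curves, and $[\Gamma]$ is the tangent vector measure of $\Gamma$. Discard the curves with an endpoint in the open set $Q_\delta$. Their $\pi$-measure is at most $|\dv A|(Q_\delta)$. What remains is a field $\tilde A$ with
\[
|\tilde A|\le|A|,\qquad\dv\tilde A=0\ \text{ in }Q_\delta,\qquad\|c_{\tilde A}-c_A\|_{L^1}\le|\dv A|(Q_\delta).
\]
Construct $\tilde B$ in the same way. By (a), $c_{\tilde A}c_{\tilde B}=0$. Since $|\dv A|(Q_\delta)$ and $|\dv B|(Q_\delta)$ tend to $0$ with $\delta$, the result follows.
\end{proof}

\begin{lemma}\label{lem-inter}
Let $A,B$ be positive fields, bounded by $M$, with $A\wedge B\ge0$.
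\begin{enumerate}
\item[(a)] If they are divergence free in $\bbh$ and $c_A=c_B=0$, then $\int_0^\infty\!\int_0^1A\wedge B\,dx\,dt\le e^{2M}$.
\item[(b)] If their divergences are finite measures on $Q$ and $Z=\{t:c_A(t)=c_B(t)=0\}$, then $\frac1r\int_Z\int_0^rA\wedge B\,dx\,dt\to0$ as $r\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take the potentials that vanish on $x=0$, so that $0\le\Phi_A,\Phi_B\le Mx$. The field $G=e^{-\Phi_A-\Phi_B}B$ is positive and has zero normal trace. Its divergence is $-e^{-\Phi_A-\Phi_B}A\wedge B$. Integrate over the trapezoid $\{0<t<R,\ 0<x<1+L(R-t)\}$. The outward fluxes through the top and the oblique side are nonnegative, so
\[
e^{-2M}\int_0^R\!\!\int_0^1A\wedge B\le\int_0^\infty e^{-\Phi_B(0,x)}\partial_x\Phi_B(0,x)\,dx\le1.
\]

(b) Put $j_r(t)=\frac1r\int_0^rA\wedge B\,dx$. Blow up at a point $t_0\in Z$ that is regular for both fields. By the div--curl lemma, the product $A\wedge B$ passes to the weak limit, and the limit fields satisfy the assumptions of (a). Hence, for every $R>0$,
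\[
\limsup_{r\to0}\frac1{Rr}\int_{t_0}^{t_0+Rr}j_r(t)\,dt\le\frac{e^{2M}}R .
\]
Integrate over $t_0\in Z$. As $j_r$ is uniformly bounded, Fatou's lemma and the continuity of translations of $\mathbf 1_Z$ in $L^1$ give $\limsup\int_Zj_r\le(t_2-t_1)e^{2M}/R$. Let $R\to\infty$.
\end{proof}

We apply these lemmas as follows, here and in Section \ref{sec-gas}. Fix a Lipschitz curve $h$ and put $u^h(t,x)=u(t,h(t)+x)$ for $x>0$; the left side is symmetric. If the production of a pair is a measure, then the field $(\eta^*,\,q^*-\dot h\eta^*)(u^h)$ has a measure as its divergence.

Every sequence $r_k\to0$ has a subsequence that generates probability measures $\nu_t$ on $K$, in the sense that
\begin{equation}\label{young}
\frac1{r_k}\int_0^{T'}\!\!\int_0^{r_k}G(t,u^h(t,x))\,dx\,dt\longrightarrow\int_0^{T'}\langle\nu_t,G(t,\cdot)\rangle\,dt
\end{equation}
for every bounded $G$ that is measurable in $t$ and continuous in $u$. The normal trace of the above field is
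\[
c_t(\eta^*,q^*)=\langle\nu_t,\,q^*-\dot h(t)\eta^*\rangle.
\]
The functional $c_t$ is continuous for the uniform norm. By separability, it is independent of the subsequence for a.e. $t$. By Lemma \ref{lem-inter}(b), if two pairs satisfy $|q^j|\le C\eta^j$ and $\eta^1q^2-\eta^2q^1\ge0$ on $K$, then for a.e. $t$,
\begin{equation}\label{nointer}
c_t(\eta^1,q^1)=c_t(\eta^2,q^2)=0\quad\Longrightarrow\quad\langle\nu_t,\eta^1q^2-\eta^2q^1\rangle=0.
\end{equation}

\subsection{Main result}
\begin{theorem}\label{thm-rich}
Assume $(\mathcal R)$, and let $u$ be an entropy solution with values in $K$ and finite entropy production.
\begin{enumerate}
\item[(1)] $u$ has flux traces.
\item[(2)] If no $\lambda_i$ is constant on a nontrivial segment of $w(\mathcal O)$ parallel to the $w_i$-axis, then $u$ has mean traces.
\item[(3)] If $(u_l,u_r,\sigma_{l,r})$ is $a$-RES and $u_0-S\in L^2$, then \eqref{cont} and \eqref{shift} hold for some shift.
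\end{enumerate}
If every compact subset of $\mathcal V$ satisfies $(\mathcal R)$, then $a$-RES is equivalent to the $a$-contraction among all entropy solutions with finite entropy production.
\end{theorem}

\begin{proof}
By Theorem \ref{thm-crit}, it suffices to prove (1) and (2).

\textbf{Step A} (The center). A pair in $\mathcal E^+_{i,\xi}$ and a pair in $\mathcal E^-_{i,\xi}$ give fields with disjoint supports. Apply Lemma \ref{lem-disj}(b) to countable dense families of such pairs. We find that for a.e. $t$, every $i$ and every rational $\xi$, the functional $c_t$ vanishes on at least one of the two spaces.

Let $w_i^*$ be the infimum of the $\xi$ in the $i$-th side of $\mathcal W$ for which $c_t=0$ on $\mathcal E^+_{i,\xi}$. Since the spaces are nested,
\begin{equation}\label{center}
c_t=0\ \text{ on }\mathcal E^+_{i,\xi}\text{ for }\xi>w_i^*,\qquad c_t=0\ \text{ on }\mathcal E^-_{i,\xi}\text{ for }\xi<w_i^*.
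\end{equation}
The point $w^*=w^*(t)$ depends only on $c_t$.

\textbf{Step B} (Reduction to the axes). Label the families so that $\lambda_1<\dots<\lambda_n$, and choose $\eps>0$ with $\lambda_{i+1}-\lambda_i\ge3\eps$ on $\mathcal W$. For each $i$, each sign and each rational $\xi$, fix a pair as in Lemma \ref{lem-pos}. Two such pairs, from families $i<j$, satisfy
\[
\eta^iq^j-\eta^jq^i\ge\eps\,\eta^i\eta^j.
\]
By \eqref{center} and \eqref{nointer}, $\nu_t$ gives no mass to $\{w_i\ne w_i^*,\ w_j\ne w_j^*\}$. So for a.e. $t$, it is supported on the $n$ lines through $w^*$ parallel to the axes.

\textbf{Step C} (The scalar problem on each axis). Put $\sigma=\dot h(t)$, and let $\lambda_i(s)$ denote $\lambda_i$ on the $i$-th line, parametrized by $w_i=s$. Let $g$ be smooth and vanish on $(-\infty,\xi]$ for some $\xi>w_i^*$. Solve the Goursat problem at $w^0=w^*$, with datum $g$ on the $i$-th line and zero on the others. The resulting pair lies in $\mathcal E^+_{i,\xi}$. On the $i$-th line, $\partial_i(q^*-\sigma\eta^*)=(\lambda_i-\sigma)g'$. So \eqref{center}, Step B and Fubini's theorem give
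\[
0=\int_{s>w_i^*}(\lambda_i(s)-\sigma)\,g'(s)\,\nu_t(\{w_i>s\})\,ds.
\]
As $g'$ is arbitrary, $\lambda_i(s)=\sigma$ whenever $s>w_i^*$ and $\nu_t(\{w_i>s\})>0$. The same argument applies to $s<w_i^*$.

By strict hyperbolicity, $\lambda_i(w^*)=\sigma$ for at most one $i$. Hence either $\nu_t=\delta_{w^*}$, or $\nu_t$ is supported on a nontrivial segment parallel to the $w_i$-axis along which $\lambda_i=\sigma$.

In the second case, the part of the segment between two points of $\supp\nu_t$ lies in $w(\mathcal O)$, by $(\mathcal R)$. Along it, $q^*-\sigma\eta^*$ is constant for every entropy pair on $\mathcal O$, and in particular so is $F(\cdot,\sigma)$. Thus in both cases $F(\cdot,\sigma)$ equals its normal trace $F_+(t)$ on $\supp\nu_t$. Take $G=|F(u,\dot h(t))-F_+(t)|$ in \eqref{young}. Since $F_+$ does not depend on the subsequence, we get \eqref{trace}.

In the second case the segment meets the open set $w(\mathcal O)$, so the assumption of (2) excludes it. Then $\nu_t=\delta_{w^*(t)}$ for every subsequence, which gives mean traces.
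\end{proof}

\begin{remark}
The assumption in (2) is sharp. If $\lambda_i\equiv\sigma$ on such a segment, then every measurable function of $x-\sigma t$ with values in the segment is a solution with zero entropy production. Such a function need not have traces on $x=\sigma t$.
\end{remark}

\section{Application to gas dynamics}\label{sec-gas}
\subsection{Framework and main result}
We consider the isentropic Euler system
\begin{equation}\label{euler}
\partial_t\rho+\partial_xm=0,\qquad\partial_tm+\partial_xP=0,\qquad P=\frac{m^2}\rho+p,\qquad p=\frac{\theta^2}\gamma\rho^\gamma,
\end{equation}
where $\gamma>1$ and $\theta=\frac{\gamma-1}2$. The constant in $p$ is a normalization. Here $u=(\rho,m)$, $v=m/\rho$, $\mathcal V=\{\rho>0\}$ and $\eta=\frac12\rho v^2+\frac p{\gamma-1}$. Solutions take values in one of the sets
\[
K_M=\{0\le\rho\le M,\ |m|\le M\rho\}.
\]
Theorem \ref{thm-rich} does not apply, because strict hyperbolicity fails at the vacuum and only part of the entropies are available there.

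Let $z=v-\rho^\theta$ and $w=v+\rho^\theta$. Put $I(u)=(z,w)$, with $I(0)=\emptyset$, and $\alpha=\frac{3-\gamma}{2(\gamma-1)}>-\frac12$. Define
\[
\chi(u,\xi)=\big((w-\xi)(\xi-z)\big)^\alpha\mathbf 1_{I(u)}(\xi),\qquad V=\theta\xi+(1-\theta)v,\qquad A(u,\xi)=(\chi,V\chi).
\]
The \emph{weak entropy pairs} are $(\eta_g,q_g)=\int g(\xi)A(\cdot,\xi)\,d\xi$, see \cite{LPT}. Up to a common positive factor, $g=1,\xi,\xi^2/2$ give $(\rho,m)$, $(m,P)$ and $(\eta,q)$. For nonnegative weights $g_1,g_2$ with $\supp g_1$ to the left of $\supp g_2$,
\begin{equation}\label{wedge}
\eta_{g_1}q_{g_2}-\eta_{g_2}q_{g_1}=\theta\iint(\xi_2-\xi_1)\chi(\xi_1)\chi(\xi_2)\,g_1(\xi_1)g_2(\xi_2)\,d\xi_1d\xi_2\ge0.
\end{equation}

In this section, \emph{finite entropy production} refers only to the pairs $(\eta_g,q_g)$ with $g$ smooth. It holds if the entropy inequality is satisfied for all convex $g$. Global solutions of this kind exist for all initial data with values in some $K_M$ \cite{DiP83,LPT,LPS}.

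\begin{theorem}\label{thm-euler}
Let $\gamma>1$.
\begin{enumerate}
\item[(1)] Every solution of \eqref{euler} with values in $K_M$ and finite entropy production has mean traces.
\item[(2)] An admissible shock satisfies the $a$-contraction among all such entropy solutions, for all $M$, if and only if it is $a$-RES.
\item[(3)] This is the case for every $1$-shock if $a$ is small, and for every $2$-shock if $a$ is large. In particular, $S(x-\sigma_{l,r}t)$ is the only such entropy solution with initial datum $S$.
\end{enumerate}
\end{theorem}

We use the compactness theorem of \cite{DiP83,LPT,LPS}, which is valid for all $\gamma>1$ (see also \cite{CP}).
\begin{itemize}
\item[$(\mathcal C)$] Let $u_k$ take values in $K_M$, and let $\partial_t\eta_g(u_k)+\partial_xq_g(u_k)$ be precompact in $H^{-1}_{loc}$ for all smooth $g$. Then a subsequence of $u_k$ converges a.e.
\end{itemize}
Only the resulting commutation relations for the Young measure enter its proof. So it is enough to check the assumption for a set of $g$ that is dense for locally uniform convergence.

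\subsection{Structural lemmas}
The first lemma provides entropies that vanish exactly where the weak ones live. Let $\Lambda$ be the Fourier multiplier $|k|^{2\alpha}$ in the variable $\xi$. Let $X=L^1(\bbr)\cap H^\alpha(\bbr)$, intersected with $C_0(\bbr)$ if $\alpha>0$.

\begin{lemma}\label{lem-kernel}
The map $u\mapsto A(u,\cdot)$ is continuous from $K_M$ to $X^2$. There is a constant $C_\alpha$ such that
\[
B(u,\xi):=C_\alpha(1,\xi)-\Lambda A(u,\xi)
\]
vanishes for $\xi\in I(u)$. If $\alpha\le0$, then $\Lambda A$ is bounded on $K_M\times\bbr$.
\end{lemma}

For $0<\alpha<1$, the identity for the first component is Getoor's formula \cite{Getoor}. A proof of the lemma is in the Appendix.

Let $c\in X$ have compact support. We denote by $\mathcal B(c)$ the set of measurable $U:\bbh\to K_M$ such that, for every smooth $g$, the field $(\eta_g,q_g)(U)$ is divergence free with constant normal trace $\int gc\,d\xi$. This set is invariant under time translations and dilations. By $(\mathcal C)$, it is compact in $L^1_{loc}$.

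\begin{proposition}\label{prop-rigid}
Assume that $c\ne0$ and that $\mathcal B(c)$ is not empty. Let $u^*$ be the state for which the closure of $I^*=I(u^*)$ is the convex hull of $\supp c$. Then $c=V\chi(u^*,\cdot)$.
\end{proposition}

\begin{proof}
For $U\in\mathcal B(c)$, there is a Lipschitz map $\Phi:\overline\bbh\to X$ with
\[
(\partial_x\Phi,-\partial_t\Phi)=A(U,\cdot),\qquad\Phi(t,0)=-tc.
\]
Then $\Psi=C_\alpha(x-\xi t)-\Lambda\Phi$ is a potential for $B(U,\cdot)$, and
\[
\Psi(t,0)=-tb,\qquad b:=C_\alpha\xi-\Lambda c.
\]
Our goal is to show that $b=0$ on $I^*$.

\textbf{Step A} (Filling). Let $I\subset I^*$ be a compact interval, possibly a point. We claim that for every $U\in\mathcal B(c)$,
\begin{equation}\label{fill}
\begin{gathered}
\Omega_I=\{(t,x):I\subset I(U(t,x))\}\ \text{ has positive measure}\\
\text{in every rectangle with a side on }x=0.
\end{gathered}
\end{equation}
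Indeed, choose smooth $g_-$ and $g_+$, supported to the left and to the right of $I$, with $\int g_\pm c\ne0$. Outside $\Omega_I$, one of the two fields $(\eta_{g_\pm},q_{g_\pm})(U)$ vanishes. So \eqref{fill} follows from Lemma \ref{lem-disj}.

\textbf{Step B} (The zeros of $c$). We claim that $c$ has at most one zero in $I^*$ if $\alpha>0$, and that $c\ne0$ a.e. in $I^*$ if $\alpha\le0$. Otherwise there are nonzero weights $g_1,g_2\ge0$, carried by $\{c=0\}$, with disjoint ordered supports in a compact interval $I\subset I^*$. We take Dirac masses if $\alpha>0$, and indicator functions if $\alpha\le0$. By Lemma \ref{lem-kernel}, the corresponding pairs are continuous on $K_M$. They give positive divergence-free fields with zero normal trace.

By Lemma \ref{lem-inter}(a), the quantity \eqref{wedge}, evaluated at $U$, is integrable on $(0,\infty)\times(0,1)$. So it vanishes on the unit square for any limit of the translates $U(\cdot+k,\cdot)$. But it is positive on $\Omega_I$, which contradicts \eqref{fill} for this limit.

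\textbf{Step C} (The case $\alpha\le0$). For a.e. $\xi$, the potential $\Phi(\cdot,\xi)$ is in $W^{1,1}$ on the unit square, and $\Psi(\cdot,\xi)$ is Lipschitz. Their traces on $x=0$ are $-tc(\xi)$ and $-tb(\xi)$. By Lemma \ref{lem-kernel}, $|A||B|=0$ a.e. So Lemma \ref{lem-disj}(a) gives $cb=0$ a.e., and $b=0$ on $I^*$ by Step B.

\textbf{Step D} (The case $\alpha>0$, away from the zero of $c$). Now $B$ and $b$ are only distributions in $\xi$, of class $H^{-\alpha}_{loc}$. Let $\varphi\in C_c^\infty(-1,1)$. A superscript $\delta$ denotes convolution in $\xi$ with $\delta^{-1}\varphi(\cdot/\delta)$. Uniformly in $u\in K_M$,
\[
\|B^\delta\|_{L^2(I^*)}\le C\delta^{-\alpha},\qquad\|B^\delta\|_{L^\infty(I^*)}\le C\delta^{-\alpha-1/2}.
\]
The product $J^\delta=A\wedge B^\delta$ vanishes unless $\xi$ is within $\delta$ of $z$ or $w$, and there $|A|\le C\delta^\alpha$. Hence
\begin{equation}\label{Jdelta}
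\|J^\delta(u,\cdot)\|_{L^1(I^*)}\le C\delta^{1/2},\qquad\|J^\delta(u,\cdot)\|_{L^\infty(I^*)}\le C\delta^{-1/2}.
\end{equation}
For each fixed $\xi$, we have $A\cdot\nabla\Phi=0$ and $A\cdot\nabla\Psi^\delta=-J^\delta$.

Assume $\int\varphi=1$, and let $c>0$ on a compact interval $I\subset I^*$. The function $W=c\Psi^\delta-b^\delta\Phi$ vanishes on $x=0$. Let $0\le\beta\le1$ be a smooth function that equals $1$ on the range of $\Phi$ over $[0,1]^2\times I$ and vanishes near $+\infty$. Since $\Phi\ge-tc$, there is $t_1>0$ such that $\beta(\Phi)=0$ for $t\le-t_1$ and $\xi\in I$.

For fixed $\xi\in I$, the field $\beta(\Phi)|W|A$ is positive and has zero normal trace, and its divergence is bounded by $C|J^\delta|$. Let $L$ bound $|V|$. For a.e. $t\in(0,1)$, integration over $\{-t_1<s<t,\ 0<x<1+L(t-s)\}$ gives
\[
\int_0^1\chi|W|(t,x,\xi)\,dx\le C\int_{-t_1}^1\int_0^{1+L(1+t_1)}|J^\delta(U,\xi)|\,dx\,ds.
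\]
If instead $c<0$ on $I$, then $\beta(\Phi)$ vanishes for large positive times, and we integrate over the future of $t$ in the same way. In both cases \eqref{Jdelta} shows that $\chi W\to0$ in $L^1((0,1)^2\times I)$.

Let $\Omega=\Omega_I\cap(0,1)^2$. At each point of $\Omega$, $\chi$ is bounded below on $I$. So, along a subsequence, $W(t,x,\cdot)\to0$ in $L^1(I)$ for a.e. $(t,x)\in\Omega$. For $g\in C_c^\infty(\operatorname{int}I)$, the duality between $H^{-\alpha}$ and $H^\alpha$ then gives
\[
\langle\Psi(t,x),gc\rangle=\langle b,g\Phi(t,x)\rangle\quad\text{a.e. in }\Omega.
\]
Both sides are Lipschitz on $\bbh$, so their $x$-derivatives agree a.e. in $\Omega$:
\[
\langle B^0(U,\cdot),gc\rangle=\langle b,g\chi(U,\cdot)\rangle .
\]
The left side is zero by Lemma \ref{lem-kernel}. By \eqref{fill}, there is a point of $\Omega$ where this holds for a countable dense set of $g$. At that point, $\chi(U,\cdot)$ is smooth and positive on $I$. Therefore $b=0$ in the interior of $I$.

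\textbf{Step E} (The case $\alpha>0$, at the zero of $c$). Suppose $c(\xi_0)=0$ with $\xi_0\in I^*$. By Steps B and D, the restriction of $b$ to $I^*$ is a finite sum $\sum_ja_j\delta_{\xi_0}^{(j)}$. In this step all functions are evaluated at $\xi=\xi_0$, so that $\Phi(t,0)=0$.

We first show that $\Phi(t,x)\ge\kappa x$ for some $\kappa>0$. If not, the invariances and the compactness of $\mathcal B(c)$ provide an element with $\Phi(0,1)=0$. Since $|\partial_t\Phi|\le L\partial_x\Phi$, its potential vanishes on the triangle $\{0<x<1-L|t|\}$. This contradicts \eqref{fill} with $I=\{\xi_0\}$.

Now take $\beta\in C_c^\infty(0,1)$ with $\beta\ge0$ and $\int\beta=1$. At each time, $\beta(\Phi)\partial_x\Phi\,dx$ is a probability measure on $(0,1/\kappa)$. For fixed $\delta$, the function
\[
N(t)=\int_0^\infty\beta(\Phi)\,\partial_x\Phi\,\Psi^\delta\,dx
\]
therefore differs from $-tb^\delta(\xi_0)$ by a bounded quantity. On the other hand, $N'=-\int\beta(\Phi)J^\delta\,dx$, so $|N'|\le C\delta^{-1/2}$ by \eqref{Jdelta}. Letting $t\to\infty$, we obtain
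\[
\Big|\sum_ja_j\,\delta^{-1-j}\varphi^{(j)}(0)\Big|=|b^\delta(\xi_0)|\le C\delta^{-1/2}
\]
for all small $\delta$. Since $\varphi$ is arbitrary, every $a_j$ vanishes.

\textbf{Step F} (Conclusion). We have shown that $\Lambda c=C_\alpha\xi$ on $I^*$. By Lemma \ref{lem-kernel}, the function $d=c-V\chi(u^*,\cdot)$ satisfies $\Lambda d=0$ on $I^*$. It belongs to $\dot H^\alpha$ and is supported in $\overline{I^*}$. By dilation and mollification, it is a limit in $\dot H^\alpha$ of functions $d_k\in C_c^\infty(I^*)$. Hence $\|d\|_{\dot H^\alpha}^2=\lim\langle\Lambda d,d_k\rangle=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-euler}}
(1) Fix $h$, and let $\nu_t$ be as in \eqref{young}. Choose a countable dense family of smooth $g$ which contains a nonnegative bump for each interval with rational endpoints. Let $t_0$ be a Lebesgue point of $\dot h$ which is regular for all the corresponding fields, and at which \eqref{nointer} holds for all pairs of bumps with disjoint ordered supports. Almost every $t_0$ has these properties. After a Galilean transformation, which only changes $M$, we may assume $\dot h(t_0)=0$. Put
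\[
\nu=\nu_{t_0},\qquad c=\langle\nu,V\chi\rangle\in X.
\]
Then $c_{t_0}(\eta_g,q_g)=\int gc$, so $c$ does not depend on the subsequence.

The functions $\dot h(t_0+r\,\cdot)$ tend to $0$ in $L^2_{loc}$. So the blow-ups $u^h(t_0+rt,rx)$ satisfy the assumption of $(\mathcal C)$ in $\bbh$, and their limits belong to $\mathcal B(c)$.

By \eqref{nointer} and \eqref{wedge}, for $\nu$-a.e. $u$ the interval $I(u)$ does not meet any open interval on which $c$ vanishes. If $c=0$, then $\nu$ is the Dirac mass at the vacuum. Otherwise $I(u)\subset I(u^*)$ for $\nu$-a.e. $u$, with $u^*$ as in Proposition \ref{prop-rigid}. Integrating the identity $c=V\chi(u^*,\cdot)$ against $\xi$ gives
\[
\langle\nu,P\rangle=P(u^*).
\]
Since $(\rho,m)$ and $(m,P)$ are entropy pairs,
\[
\partial_wP=(v+\theta\rho^\theta)^2\,\partial_w\rho,\qquad\partial_zP=(v-\theta\rho^\theta)^2\,\partial_z\rho,\qquad\partial_w\rho>0>\partial_z\rho.
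\]
Each square vanishes at most once on the relevant coordinate line. So $P(u)<P(u^*)$ whenever $I(u)\subsetneq I(u^*)$, and therefore $\nu=\delta_{u^*}$. As $u^*$ depends only on $c$, \eqref{young} gives the mean traces.

(2) Necessity follows from Theorem \ref{thm-crit}. For sufficiency, we check the assumptions of Proposition \ref{prop-shift} on $K_M$. No discontinuity joins the vacuum to another state, since \eqref{RH} would force $p=0$ at that state. So $(\mathcal H2)$ holds on $K_M$.

The bound \eqref{Lbound} holds near each point of $\mathcal V$, as in the proof of Theorem \ref{thm-crit}. At the vacuum, a direct computation gives
\[
\phi(0)=p_l-ap_r,\qquad\psi(0)=p_lv_l-ap_rv_r.
\]
If $\phi(0)\ne0$, the bound is trivial nearby. If $\phi(0)=0$, then $\psi(0)=p_l(v_l-v_r)>0$, because the velocity decreases across an admissible shock. Then $-\psi\le0$ near the vacuum. By compactness, \eqref{Lbound} holds on $K_M$.

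(3) For such weights, the shocks of \eqref{euler} are $a$-RES by \cite{V13} and \cite[Theorem 4.1]{KV}. If $u_0=S$, then \eqref{cont} and \eqref{shift} give $u(t,x)=S(x-\sigma_{l,r}t)$. \qed

\section{Appendix}
We prove Lemma \ref{lem-kernel}. Put $\chi_1(s)=(1-s^2)^\alpha\mathbf 1_{|s|<1}$, $r=\rho^\theta$ and $s=(\xi-v)/r$. Then
\[
\chi=r^{2\alpha}\chi_1(s),\qquad V=v+\theta rs,\qquad\theta(2\alpha+1)=1.
\]
The Fourier transform $\hat\chi_1$ is smooth and is $O(|k|^{-1-\alpha})$ at infinity. So $\chi_1\in\dot H^\alpha$. By scaling, $\|\chi\|_{L^1}$ and $\|\chi\|^2_{\dot H^\alpha}$ are constant multiples of $\rho$. For $\alpha>-\frac12$, the norms of $H^\alpha$ and $\dot H^\alpha$ are equivalent on functions supported in a fixed interval. This gives the continuity of $u\mapsto A(u,\cdot)$, up to the vacuum.

In the sense of distributions,
\begin{equation}\label{ode}
(1-s^2)\chi_1'+2\alpha s\chi_1=0,\qquad\text{that is,}\qquad k\hat\chi_1''+(2\alpha+2)\hat\chi_1'+k\hat\chi_1=0.
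\end{equation}
Then $G=k|k|^{2\alpha}\hat\chi_1$ solves $kG''-2\alpha G'+kG=0$. This holds across $k=0$, where $G$ and $kG'$ are absolutely continuous. It is the second equation of \eqref{ode}, with $\alpha$ replaced by $-\alpha-1$. Hence $y=(\Lambda\chi_1)'$ solves the first one with the same replacement. So on $(-1,1)$ it is a multiple of the even function $(1-s^2)^{-\alpha-1}$. Since $y$ is odd, it vanishes there, and $\Lambda\chi_1$ equals a constant $C_\alpha$ on $(-1,1)$.

Next, taking Fourier transforms shows that
\[
\big(\Lambda(s\chi_1)\big)'=s(\Lambda\chi_1)'+(2\alpha+1)\Lambda\chi_1.
\]
As $\Lambda(s\chi_1)$ is odd, it equals $(2\alpha+1)C_\alpha s$ on $(-1,1)$. Scaling back, we find on $I(u)$
\[
\Lambda\chi=C_\alpha,\qquad\Lambda(V\chi)=C_\alpha(v+rs)=C_\alpha\xi.
\]

If $\alpha=0$, the boundedness of $\Lambda A$ is obvious. If $\alpha<0$, then $\Lambda$ is the convolution with a positive multiple of $|\xi|^{-1-2\alpha}$. The function $\Lambda\chi_1$ is bounded, because $\alpha+(-1-2\alpha)>-1$. Finally, $\Lambda\chi=(\Lambda\chi_1)(s)$ and $|\Lambda(V\chi)|\le C\Lambda\chi$. \qed

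\end{document}
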